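\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator*{\pr}{\mathsf{Pr}}
\DeclareMathOperator*{\ex}{\mathbb{E}}
\newcommand{\dpm}{\{1,-1\}}
\newcommand{\sign}{\mathsf{sign}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}

\title{A Simple Pseudorandom Generator for\\ Polynomial Threshold Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Meka and Zuckerman that degree $d$
polynomial threshold functions (PTFs) on $n$ bits have an explicit pseudorandom
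generator with error $\eps$ and seed length $2^{O(d)}\log n/\eps^{8d+3}$. We show
that any $k$-wise independent distribution with $k=2^{O(d)}/\eps^{7}$ will do,
which also improves the seed length to $2^{O(d)}\log n/\eps^{7}$.

The proof stays on the Boolean cube. It has no hash functions, hybrid argument,
invariance principle, Carbery--Wright inequality or critical index. Its tools are
hypercontractivity and the recent $O(d\sqrt n)$ bound on the average sensitivity
of PTFs, whose short proof is included.
\end{abstract}

\section{Introduction}

A polynomial threshold function (PTF) of degree $d$ is the sign of a real
polynomial of degree at most $d$, evaluated on $\dpm^n$; we take $\sign(0)=1$.
These functions arise throughout circuit complexity and learning theory, and the
case $d=1$ is the class of halfspaces. A basic derandomization problem is to
produce, from few random bits, an input that no low-degree PTF can tell from a
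uniform one.

\begin{definition}
A distribution $\mu$ on $\dpm^n$ $\eps$-fools a function $f$ if the means of $f$
under $\mu$ and under the uniform distribution differ by at most $\eps$. A map
$G:\{0,1\}^s\to\dpm^n$ is a pseudorandom generator (PRG) for a class of
functions, with error $\eps$ and seed length $s$, if its output on a uniform seed
$\eps$-fools every function in the class. It is explicit if it runs in polynomial
time.
\end{definition}

Our subject is the main theorem of Meka and Zuckerman.

\begin{theorem}[{\cite[Theorem 1.2]{MZ}}]\label{th:mz}
For all $n\ge2$, $d\ge1$ and $0<\eps<1$, degree $d$ PTFs on $n$ variables have an
explicit PRG with error $\eps$ and seed length $2^{O(d)}\log n/\eps^{8d+3}$.
\end{theorem}

Call a distribution on $\dpm^n$ \emph{$k$-wise independent} if every set of at
most $k$ coordinates is uniformly distributed. Such a distribution can be sampled
with $O(k\log n)$ bits, so Theorem~\ref{th:mz} is a consequence of the following.

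\begin{theorem}\label{th:main}
For all $d\ge1$ and $0<\eps<1$ there is $k=2^{O(d)}/\eps^7$ such that every
$k$-wise independent distribution on $\dpm^n$ $\eps$-fools every degree $d$ PTF.
\end{theorem}

All implied constants in this paper are absolute. The separate results of
\cite{MZ} on halfspaces and spherical caps are not treated here. The earlier work
closest to Theorem~\ref{th:main} is as follows.

\begin{enumerate}
\item Meka and Zuckerman hash the coordinates into buckets and fill each bucket
from its own $k$-wise independent sample. Their analysis combines a blockwise
version of the invariance principle \cite{MOO}, the Carbery--Wright inequality
\cite{CW}, and the critical index lemmas of \cite{DSTW,HKM}. The Carbery--Wright
step puts a factor $d$ in the error \cite[Theorem 5.2]{MZ}, and hence a factor
$d^{O(d)}$ in the seed; later papers such as \cite{DK} quote the result as
$(d/\eps)^{O(d)}\log n$. Our proof gives the factor $2^{O(d)}$ as stated.
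\item Kane \cite{Kane17} reanalyzed that generator using a structure theorem for
Gaussian polynomials. He obtained seed length $O_{c,d}(\log n/\eps^{11+c})$ for
every $c>0$, with a very rapidly growing dependence on $d$.
\item Bounded independence was known to suffice on the cube with
$k=\tilde O(\eps^{-2})$ for $d=1$ \cite{DGJSV}, with $k=\tilde O(\eps^{-9})$ for
$d=2$ \cite{DKN}, and with $k=O_d(\eps^{-2^{O(d)}})$ in general \cite{Kane11}.
\item For Gaussian inputs, Diakonikolas and Kane \cite{DK} recently showed that
$k=\tilde O(d^2/\eps^2)$ suffices. Their proof uses the Ornstein--Uhlenbeck wave
operator and bounds on the derivatives of a polynomial at a Gaussian point.
\end{enumerate}

The theme of our proof is that one statement about random restrictions
(Lemma~\ref{lm:restrict}) supplies both the smoothing and the anti-concentration
that are needed. That statement follows quickly from OpenAI's bound on the
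average sensitivity of PTFs \cite{OAI}. Appendix~\ref{app:as} gives their
argument in full, so apart from the standard construction of $k$-wise independent
bits, hypercontractivity is the only result we use without proof.

\subsection{Outline of the Proof}

Let $\mu$ be $k$-wise independent. By symmetry it is enough to bound
$\pr_\mu[P\ge0]$ from above. For any functions $w_c$, indexed by finitely many
numbers $c>0$, we have pointwise
\begin{equation}\label{eq:key}
\one_{P\ge0}\ \le\ \Bigl|1-\sum_c w_c\Bigr|+\sum_c\bigl|w_c\cdot(1+P/c)\bigr|,
\end{equation}
because $1+P/c\ge1$ wherever $P\ge0$. If the $w_c$ have low degree, each term on
the right has the same $L^2$ norm under $\mu$ as under the uniform distribution.
We therefore want $w_c$ to behave like the indicator of the event $P\approx-c$.
This use of bands of values and of the multiplier $1+P/c$ is taken from
Diakonikolas and Kane \cite{DK}.

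In place of their wave operator we use random restrictions. Let $u_c(x)$ be the
probability that $P$ stays close to $-c$ when a small random set of coordinates
of $x$ is set free. The Fourier weight of $u_c$ decays exponentially, and $w_c$
is simply its low-degree part.

This works when $|P|$ is rarely below $\theta\|P\|_2$, and the cost is polynomial
in $\log(1/\theta)$. A very weak anti-concentration bound is therefore enough. We
prove one for polynomials with no influential variable, and reduce to that case
by querying influential variables one at a time.

\section{Random Restrictions of PTFs}

We first fix notation. Unless a distribution is named, probabilities and norms
refer to the uniform distribution on the cube. We write functions on the cube as
multilinear polynomials $P=\sum_S\hat P(S)\prod_{i\in S}x_i$, and ``degree $d$''
means degree at most $d$. For $B\subseteq[n]$ and $x\in\dpm^n$, let $P_{B,x}$ be
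the polynomial in the variables of $B$ obtained by fixing the other variables as
in $x$. Let $x^{\oplus i}$ be $x$ with its $i$th coordinate flipped. Throughout,
\[
\gamma=9^{-d}/4,\qquad \kappa=16d/\gamma=2^{O(d)}.
\]

\begin{theorem}[Hypercontractivity, {\cite[Theorem 9.21]{OD}}]\label{th:hyper}
If $Q$ has degree $d$ and $q\ge2$, then $\|Q\|_q\le(q-1)^{d/2}\|Q\|_2$.
\end{theorem}

\begin{fact}\label{fct:pz}
If $Q$ has degree $d$ and $\pr[A]\ge1-\gamma$, then
$\|Q\|_2^2\le2\ex[Q^2\one_A]$.
\end{fact}
\begin{proof}
By Cauchy--Schwarz and Theorem~\ref{th:hyper},
$\ex[Q^2(1-\one_A)]\le\sqrt\gamma\,\|Q\|_4^2\le\|Q\|_2^2/2$.
\end{proof}

\begin{theorem}[OpenAI \cite{OAI}; see Appendix~\ref{app:as}]\label{th:as}
Every degree $d$ PTF $f$ on $n$ variables satisfies
$\sum_{i=1}^n\pr_x[f(x)\ne f(x^{\oplus i})]\le8d\sqrt n$.
\end{theorem}

The next lemma says that freeing a random block of variables seldom moves $P$
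far from an interval that contains its value. It is in the spirit of the
restriction lemma of Kabanets, Kane and Lu \cite{KKL}. The passage from single
variables to blocks is standard \cite{DRST,HKM}.

\begin{lemma}\label{lm:restrict}
Let $P$ have degree $d$, let $c\in\mathbb R$ and $\rho\ge0$, and let
$B_1,\dots,B_r$ be a partition of $[n]$, with empty blocks allowed. For
independent uniform $x\in\dpm^n$ and $a\in[r]$,
\[
\pr_{x,a}\bigl[\,|P(x)-c|\le\rho\ \text{ and }\ \|P_{B_a,x}-c\|_2>2\rho\,\bigr]
\le\kappa/\sqrt r .
\]
\end{lemma}
\begin{proof}
Obtain $y$ from $x$ by resampling the coordinates in $B_a$. We first show that
$\pr[f(x)\ne f(y)]\le8d/\sqrt r$ for every degree $d$ PTF $f$. Draw independent
uniform $x',x''\in\dpm^n$. For $b\in\dpm^r$, let $z(b)$ agree on each block $B_j$
with $x'$ if $b_j=1$, and with $x''$ otherwise. Each coordinate of $z(b)$ is
affine in $b$, so $f(z(b))$ is a degree $d$ PTF in $b$. For uniform $b$ the pair
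$(z(b),z(b^{\oplus a}))$ is distributed as $(x,y)$, and Theorem~\ref{th:as} gives
the bound.

Now fix $(x,a)$ in the event of the lemma. Then $|P(y)-c|>\rho$ with probability
at least $\gamma$ over $y$, since otherwise Fact~\ref{fct:pz} would give
$\|P_{B_a,x}-c\|_2^2\le2\rho^2$. For each such $y$, one of the two PTFs
$\sign(\rho\pm(P-c))$ differs at $x$ and $y$. So the event has probability at
most $16d/(\gamma\sqrt r)$.
\end{proof}

\section{Main Generator Construction}\label{sec:gen}

The generator is the textbook source of $k$-wise independent bits (see
\cite{ABI}). We may assume $k\le n$. Fix distinct elements $a_1,\dots,a_n$ of the
field with $2^{\lceil\log_2n\rceil}$ elements. The seed lists the coefficients of
a univariate polynomial $g$ of degree less than $k$ over this field, and the
$i$th output is $1$ or $-1$ according to the first bit of $g(a_i)$. By
interpolation the output is $k$-wise independent. The seed length is
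$k\lceil\log_2n\rceil$.

We use two properties of a $k$-wise independent distribution. Polynomials of
degree $k$ have the same mean as under the uniform distribution. After
conditioning on the values of $j\le k$ coordinates, the others are $(k-j)$-wise
independent.

\section{PRGs for Polynomial Threshold Functions}

Fix $0<\eps<1/4$. We obtain error $O(\eps)$ and rescale $\eps$ at the end.

\subsection{PRGs for Anti-concentrated Polynomials}

\begin{theorem}\label{th:anti}
Let $0<\theta\le\eps$ and $L=\ln(1/\theta)$. There is $k_0=2^{O(d)}L^5/\eps^6$
with the following property. If $P$ has degree $d$ and
$\pr[\,|P|\le\theta\|P\|_2\,]\le3\eps$, then every $k_0$-wise independent
distribution $\mu$ satisfies
\[
\pr_\mu[P\ge0]\le\pr[P\ge0]+O(\eps).
\]
\end{theorem}

We need one lemma, which says that an average over random restrictions can be
truncated safely, even after multiplication by a polynomial.

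\begin{lemma}\label{lm:trunc}
Let $t,\ell$ be positive integers, and let $F\subseteq[n]$ contain each element
independently with probability $1/t$. For each $F$, let $g_F:\dpm^n\to[0,1]$ be a
function that does not depend on the coordinates in $F$. Let $u=\ex_F[g_F]$, and
let $w$ be the part of $u$ of degree at most $\ell$. Then for every $Q$ of degree
$d$,
\[
\|(u-w)\,Q\|_2\le(9t)^{d+1}e^{-\ell/(4t)}\,\|Q\|_2 .
\]
\end{lemma}
\begin{proof}
Since $\hat g_F(S)=0$ unless $S\cap F=\emptyset$, Cauchy--Schwarz gives
$\hat u(S)^2\le(1-1/t)^{|S|}\ex_F[\hat g_F(S)^2]$. By Parseval, the homogeneous
degree $j$ part $u^{=j}$ of $u$ has $\|u^{=j}\|_2\le e^{-j/(2t)}$.

Put $p=2+1/(2t)$ and $q=8t+2$, so that $1/p+1/q=1/2$. Theorem~\ref{th:hyper}
gives $\|u^{=j}\|_p\le e^{j/(4t)}\|u^{=j}\|_2\le e^{-j/(4t)}$. Summing over
$j>\ell$, we get $\|u-w\|_p\le4t\,e^{-\ell/(4t)}$. The same theorem gives
$\|Q\|_q\le(9t)^{d/2}\|Q\|_2$, and H\"older's inequality finishes the proof.
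\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:anti}]
Scale $P$ so that $\|P\|_2=1$. Set
\[
\eta=\eps^2/L,\qquad
\cC=\{\theta(1+\eta)^j: j=0,1,2,\dots\}\cap[\theta,1/\theta],\qquad
t=\lceil(\kappa|\cC|/\eps)^2\rceil .
\]
Then $|\cC|\le5L/\eta$ and $t=2^{O(d)}L^4/\eps^6$. Let $F$ be as in
Lemma~\ref{lm:trunc}. Give the pair $(F,x)$ the \emph{label} $c$ if $c$ is the
least element of $\cC$ with
\[
\|P_{F,x}+c\|_2\le2\eta c ,
\]
and leave it unlabeled if there is no such element. The label does not depend on
the coordinates of $x$ in $F$. Let $g_{F,c}(x)$ be the indicator that $(F,x)$ has
label $c$, and put $u_c=\ex_F[g_{F,c}]$ and $u=\sum_{c\in\cC}u_c$. Note that
$0\le u\le1$.

\begin{claim}\label{clm:u}
$\|1-u\|_2^2\le\pr[P\ge0]+5\eps$, and $\sum_{c\in\cC}\|u_c(1+P/c)\|_2\le5\eps$.
\end{claim}
\begin{proof}
We have $\|1-u\|_2^2\le\ex[1-u]$, which is the probability that $(F,x)$ is
unlabeled. By the hypothesis and Chebyshev's inequality,
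$|P(x)|\notin[\theta,1/\theta]$ with probability at most $3\eps+\theta^2\le4\eps$.
If $P(x)\in[-1/\theta,-\theta]$, then $|P(x)+c|\le\eta c$ for some $c\in\cC$. The
set $F$ is distributed as a random block of a uniformly random partition of $[n]$
into $t$ blocks. So for each $c$, Lemma~\ref{lm:restrict} bounds the probability
that $|P(x)+c|\le\eta c$ and $(F,x)$ is unlabeled by
$\kappa/\sqrt t\le\eps/|\cC|$. A union bound over $c$ proves the first part.

For the second part, apply Jensen's inequality and then average over the
coordinates in $F$:
\[
\|u_c(1+P/c)\|_2^2\le\ex_{F,x}\bigl[g_{F,c}(x)\,(1+P(x)/c)^2\bigr]
=\ex_{F,x}\bigl[g_{F,c}(x)\,\|1+P_{F,x}/c\|_2^2\bigr]\le4\eta^2\ex[u_c].
\]
Since $\sum_c\ex[u_c]\le1$, Cauchy--Schwarz bounds the sum in the claim by
$2\eta\sqrt{|\cC|}\le2\sqrt{5\eta L}\le5\eps$.
\end{proof}

Let $w_c$ be the part of $u_c$ of degree at most $\ell$, where
\[
\ell=\Bigl\lceil4t\ln\frac{2(9t)^{d+1}|\cC|}{\theta\eps}\Bigr\rceil=O(td^2L),
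\]
and let $k_0=2(\ell+d)$. Both $Q=1$ and $Q=1+P/c$ have $\|Q\|_2\le2/\theta$, so
for both of them Lemma~\ref{lm:trunc} gives $\|(u_c-w_c)Q\|_2\le\eps/|\cC|$.

Now take $L^2(\mu)$ norms in \eqref{eq:key} and use the triangle inequality. The
square of each term on the right is a polynomial of degree $k_0$, so its mean
under $\mu$ equals its uniform mean. Hence, by Claim~\ref{clm:u},
\begin{align*}
\sqrt{\pr\nolimits_\mu[P\ge0]}
&\le\Bigl\|1-\sum_cw_c\Bigr\|_2+\sum_c\|w_c(1+P/c)\|_2\\
&\le\|1-u\|_2+\sum_c\|u_c(1+P/c)\|_2+2\eps
\ \le\ \sqrt{\pr[P\ge0]+5\eps}+7\eps .
\end{align*}
Squaring proves the theorem.
\end{proof}

\subsection{Regular Polynomials and Decision Trees}

We next show that a few queries usually make a polynomial anti-concentrated. The
parameters are
\[
r=\lceil(\kappa/\eps)^2\rceil,\qquad \tau=\frac1{2dr},\qquad
\alpha=(2r^d)^{-2},\qquad \Lambda=\frac4{\alpha\eps},\qquad \theta=\Lambda^{-d}.
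\]
Thus $\theta\le\eps$ and $L=\ln(1/\theta)=O(d^3\log(1/\eps))$. We measure
influence in a norm that favors high degrees, like the hypervariance of
\cite{OST}.

\begin{definition}
Let $N(P)=\sum_S\Lambda^{|S|}\hat P(S)^2$ and
$N_i(P)=\sum_{S\ni i}\Lambda^{|S|}\hat P(S)^2$. A nonzero polynomial $P$ is
\emph{regular} if $N_i(P)\le\tau N(P)$ for every $i$.
\end{definition}

Note that $\sqrt N$ is a norm, and that
$\|P\|_2^2\le N(P)\le\Lambda^d\|P\|_2^2$ when $P$ has degree $d$. The idea of
deducing anti-concentration from average sensitivity on disjoint blocks comes
from Meka, Nguyen and Vu \cite{MNV}.

\begin{lemma}\label{lm:regular}
If $P$ is regular and has degree $d$, then
$\pr[\,|P|\le\theta\|P\|_2\,]\le3\eps$.
\end{lemma}
\begin{proof}
For $B\subseteq[n]$, let $P_B$ be the sum of the terms of $P$ whose variables all
lie in $B$. Call $B$ \emph{heavy} if $N(P_B)\ge\alpha N(P)$. We first find a
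partition with many heavy blocks.

Draw sets $S_1,\dots,S_r$ independently, each equal to $S$ with probability
$\Lambda^{|S|}\hat P(S)^2/N(P)$. By regularity, given the earlier sets, each set
meets their union with probability at most $dr\tau=1/2$. So the sets are pairwise
disjoint with probability at least $2^{-r}$. Independently, put each $i\in[n]$
into one of $B_1,\dots,B_r$ uniformly at random. Then
\[
\ex\Bigl[\,\prod_{a=1}^r\frac{N(P_{B_a})}{N(P)}\Bigr]
=\pr[\,S_a\subseteq B_a\text{ for all }a\,]\ge2^{-r}r^{-dr}=\alpha^{r/2}.
\]
Fix a partition for which the product is at least $\alpha^{r/2}$. No factor
exceeds $1$, so at least half of its blocks are heavy.

Let $B$ be heavy. By Parseval in the variables outside $B$,
\[
\ex_x[N(P_{B,x}-P_B)]=\sum_{S\not\subseteq B}\Lambda^{|S\cap B|}\hat P(S)^2
\le\frac{N(P)}\Lambda=\eps\cdot\frac{\alpha N(P)}4 .
\]
By Markov's inequality, $N(P_{B,x}-P_B)\le\alpha N(P)/4$ for all but an $\eps$
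fraction of $x$. For these $x$ the triangle inequality gives
$N(P_{B,x})\ge\alpha N(P)/4$. Since $\alpha/4=1/(\eps\Lambda)>4\theta$, it follows
that
\[
\|P_{B,x}\|_2^2\ge\Lambda^{-d}(\alpha/4)\|P\|_2^2>(2\theta\|P\|_2)^2 .
\]
Lemma~\ref{lm:restrict} with $c=0$ and $\rho=\theta\|P\|_2$ now gives
$\frac12\bigl(\pr[\,|P|\le\rho\,]-\eps\bigr)\le\kappa/\sqrt r\le\eps$.
\end{proof}

The following lemma takes the place of the regularity lemmas in
\cite{DSTW,HKM,MZ}. As there, the tree is built in rounds that each succeed with
probability $2^{-O(d)}$. Here a round is analyzed with the potential $N$, and
there is only one kind of good leaf. Potentials of this type are familiar from
regularity lemmas for Boolean functions; see \cite{Jones}.

\begin{lemma}\label{lm:tree}
Let $P$ have degree $d$ and no zero on $\dpm^n$. There is a decision tree of
depth at most $D=2^{O(d)}\log^2(1/\eps)/\eps^2$ such that, with probability at
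least $1-\eps$, a uniform input reaches a leaf at which the restriction of $P$ is
regular.
\end{lemma}
\begin{proof}
While the current restriction $Q$ is not regular, query the first variable $x_i$
with $N_i(Q)>\tau N(Q)$. Write $Q=Q'+x_iQ''$ with $Q',Q''$ free of $x_i$, so that
$N(Q)=N(Q')+\Lambda N(Q'')$ and $N_i(Q)=\Lambda N(Q'')$. The expected value of
$N$ after the query is
\begin{equation}\label{eq:drop}
N(Q')+N(Q'')=N(Q)-(1-1/\Lambda)N_i(Q)\le(1-\tau/2)N(Q).
\end{equation}

Start this procedure from any restriction $Q$ of $P$, and put
$m=\lceil(2/\tau)\ln(3\Lambda^d)\rceil$. Let $A_j$ be the event that at least $j$
queries are made, and on this event let $Q_j$ be the restriction after $j$
queries. By \eqref{eq:drop},
$\ex[\one_{A_{j+1}}N(Q_{j+1})]\le(1-\tau/2)\ex[\one_{A_j}N(Q_j)]$. Therefore
\[
\ex[\one_{A_m}Q^2]=\ex[\one_{A_m}\|Q_m\|_2^2]\le\ex[\one_{A_m}N(Q_m)]
\le e^{-\tau m/2}\Lambda^d\|Q\|_2^2\le\|Q\|_2^2/3 .
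\]
As $Q\ne0$, Fact~\ref{fct:pz} forces $\pr[A_m]<1-\gamma$. So whatever has
happened before, the procedure stops within the next $m$ queries with probability
at least $\gamma$. Cut it off after $D=m\lceil\ln(1/\eps)/\gamma\rceil$ queries.
The probability that it has not stopped by then is at most $\eps$.
\end{proof}

\subsection{PRGs for Arbitrary PTFs}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $f=\sign(P)$ with $P$ of degree $d$. Adding a small positive constant to $P$
does not change $f$, so we may assume that $P$ has no zero on the cube. Take the
tree of Lemma~\ref{lm:tree}, and take $k_0$ from Theorem~\ref{th:anti} with
$\theta=\Lambda^{-d}$. Let $\mu$ be $k$-wise independent, where
\[
k=D+k_0=2^{O(d)}\log^5(1/\eps)/\eps^6\le2^{O(d)}/\eps^7 .
\]
Each leaf is reached with the same probability under $\mu$ as under the uniform
distribution. Conditioned on a leaf, the unqueried coordinates are $k_0$-wise
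independent. At a leaf where the restriction of $P$ is regular,
Lemma~\ref{lm:regular} lets us apply Theorem~\ref{th:anti}. The other leaves have
total probability at most $\eps$. Averaging over the leaves gives
\[
\pr_\mu[P\ge0]\le\pr[P\ge0]+O(\eps).
\]
The same bound holds for $-P$. Since $P$ has no zero, the two bounds together
show that $\mu$ fools $f$ with error $O(\eps)$. Dividing $\eps$ by a large enough
constant completes the proof.
\end{proof}

With this $k$, the generator of Section~\ref{sec:gen} has seed length
$2^{O(d)}\log n/\eps^7$. Since $7<8d+3$, Theorem~\ref{th:mz} follows.

\appendix
\section{Average Sensitivity of PTFs}\label{app:as}

The argument in this appendix is that of \cite{OAI}, in condensed form.

\begin{proof}[Proof of Theorem~\ref{th:as}]
Let $f=\sign(P)$. We may assume that $P$ has no zero on the cube, and that
$d\le\sqrt n$, since otherwise the bound is trivial. We use matrices indexed by
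$\dpm^n$, with the norm $\|A\|^2=2^{-n}\sum_{x,y}|A_{xy}|^2$. Let
$V_j=\{\sqrt{|P|}\,Q:\deg Q\le j\}$ and $V_{-1}=\{0\}$. For $0\le j\le n$, the
orthogonal projection $\Pi_j$ onto $V_j\cap V_{j-1}^\perp$ has rank $\binom nj$,
and these projections sum to the identity. Put
\[
M=\sum_j(j-n/2)\,\Pi_j,\qquad \omega(x,y)=2^{2-n}M_{xy}^2 .
\]
We regard $\omega(x,y)$ as the weight of the ordered pair $(x,y)$. The total
weight is $4\|M\|^2=n$, by the variance of the binomial distribution.

\medskip\noindent\emph{Edges and distant pairs.}
Let $Z_i$ be multiplication by $x_i$. It is symmetric and maps $V_j$ into
$V_{j+1}$, so $\Pi_jZ_i\Pi_l=0$ when $|j-l|>1$. Let
$W=\sum_j\mathrm i^j\Pi_j$, which is unitary. Comparing blocks, and using
$\sin(\pi s/2)=s$ for $s\in\{-1,0,1\}$, we get
\[
MZ_i-Z_iM=(WZ_iW^*-W^*Z_iW)/(2\mathrm i).
\]
This matrix has operator norm at most $1$, so its rows have length at most $1$.
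Its entries are $M_{xy}(y_i-x_i)$. Hence
$\sum_{y:\,y_i\ne x_i}\omega(x,y)\le2^{-n}$ for all $x$ and $i$. In particular,
each ordered edge of the cube has weight at most $2^{-n}$. Summing over $x$ and
$i$ gives $\sum_{x,y}\omega(x,y)(\mathrm{dist}(x,y)-1)\le0$, where
$\mathrm{dist}$ is Hamming distance. So the pairs at distance at least $2$ weigh
no more in total than the diagonal pairs $(x,x)$.

\medskip\noindent\emph{Pairs of equal sign.}
Let $H$ be multiplication by $h(x)=f(x)\prod_ix_i$. If $\deg Q\le j$ and
$\deg Q'\le l$ with $j+l<n-d$, then
\[
\bigl\langle\sqrt{|P|}\,Q,\ H\sqrt{|P|}\,Q'\bigr\rangle
=\sum_xP(x)Q(x)Q'(x)\prod_ix_i=0 .
\]
Thus $\Pi_jH\Pi_l=0$ when $j+l<n-d$. Let $(X,Y)$ take the value
$(j-n/2,\,l-n/2)$ with probability $\|\Pi_jH\Pi_l\|^2$. Since $H$ is orthogonal,
this is a probability distribution, and each of $X,Y$ is a centered
$\mathrm{Bin}(n,1/2)$ variable. Moreover $X+d\ge-Y$ always, and
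\[
\sum_{h(x)=h(y)}\omega(x,y)=\|MH+HM\|^2=\ex[(X+Y)^2]\le\ex[(X+d+Y)^2].
\]
The function $\phi(a)=a|a|$ satisfies $(a-b)^2\le2(\phi(a)-\phi(b))$ for
$a\ge b$. Since $-Y$ is distributed as $X$, the right side above is at most
\[
2\ex[\phi(X+d)-\phi(X)]\le2\bigl(2d\ex|X|+d^2\bigr)\le2d\sqrt n+2d^2\le4d\sqrt n .
\]

\medskip\noindent\emph{Counting edges.}
The diagonal pairs and the edges with $f(x)\ne f(y)$ all have $h(x)=h(y)$, so
together they weigh at most $4d\sqrt n$. The pairs at distance at least $2$
therefore also weigh at most $4d\sqrt n$. This leaves weight at least
$n-8d\sqrt n$ on the ordered edges with $f(x)=f(y)$, so there are at least
$2^n(n-8d\sqrt n)$ of them. Of the $n2^n$ ordered edges, at most
$8d\sqrt n\,2^n$ thus have $f(x)\ne f(y)$.
\end{proof}

\end{document}
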